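\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\og}{\overline{\gamma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{The time constant for Bernoulli percolation is differentiable outside a countable set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract}: Let $\mu_p(x)$ be the time constant in direction $x$ for the chemical distance in supercritical bond percolation on $\Z^d$, $d\geq 2$. The map $p\mapsto\mu_p(x)$ is known to be locally Lipschitz on $]p_c,1]$. We show that, outside a countable set, it is differentiable and its derivative is continuous. More precisely, as long as $\mu_p(x)>\|x\|_1$, the map is locally semiconcave for some modulus, and it has strictly negative left and right derivatives at every point. The main step is to prove that closing one edge of a geodesic typically changes the geodesic only near that edge. The same argument shows that, when $\mu_p(x)>\|x\|_1$, the fluctuations of the chemical distance diverge in every dimension.

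\section{Introduction}

First passage percolation goes back to Hammersley and Welsh \cite{HW}. One attaches i.i.d.\ passage times with law $G$ to the edges of $\Z^d$, $d\geq2$, and one studies the least time needed to travel between two vertices. The time between $0$ and $nx$ grows linearly with $n$, and its growth rate $\mu_G(x)$ is the time constant; see \cite{Kesten,ADH}.

Infinite passage times are allowed, provided that the edges with a finite time percolate \cite{GM04,CT}. The basic example is $G=p\delta_1+(1-p)\delta_\infty$ with $p>p_c=p_c(d)$. The travel time is then the chemical distance $D$, that is, the graph distance in bond percolation of parameter $p$. Let $\cC$ be the infinite cluster. For $y\in\R^d$, let $\widetilde y$ be the vertex of $\cC$ closest to $\lfloor y\rfloor$, ties being broken by a translation invariant rule. There is a norm $\mu_p$ such that
$$\lim_{n\to\infty}\frac1nD(\widetilde0,\widetilde{nx})=\mu_p(x)\qquad\text{in probability}.$$

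The continuity of $G\mapsto\mu_G$ is due to Cox and Kesten \cite{CK,Kesten} for finite passage times, and to Garet, Marchand, Procaccia and Th\'eret \cite{GMPT} in general. For the chemical distance, Dembin \cite{Dembin} found a modulus of continuity of order $h|\log h|$, and Cerf and Dembin removed the logarithm.

\begin{thm}[Theorem 1.2 in \cite{CD}]\label{thmCD}
For every $p_0>p_c$, there exists $\kappa_0$ such that
$$\forall p,q\in[p_0,1]\quad\forall x\in\R^d\qquad|\mu_p(x)-\mu_q(x)|\leq\kappa_0|q-p|\,\|x\|_2\,.$$
\end{thm}

\noindent Can, Nakajima and Nguyen \cite{CNN} gave a shorter proof, which covers the laws $pF+(1-p)\delta_\infty$. Dubin and Gorski \cite{DG} treated continuum percolation. Gu, Hutchcroft and Li \cite{GHL} found the order of $\mu_p$ near $p_c$ in high dimensions. To our knowledge, theorem \ref{thmCD} is still the best regularity known in the variable $p$. Differentiability in the variable $x$ was obtained recently for some planar models \cite{OpenAI,JRS}; this is a different question, and we do not use these works. Singularities do occur in related settings. Yukich and Zhang \cite{YZ} found directions in which the time constant of a two-valued planar model is not three times differentiable in $p$. For some atomic laws, the time constant has corners as a function of a shift of the passage times \cite{SZ,KRS}.

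We always have $\mu_p(x)\geq\|x\|_1$, and equality holds in some directions when oriented paths percolate \cite{DL,GM04}. We set
$$\cI_x=\big\{\,p\in\,]p_c,1[\;:\;\mu_p(x)>\|x\|_1\,\big\}\,.$$
This is an open interval with left endpoint $p_c$, and it is the whole of $]p_c,1[$ when $x$ lies on an axis. To the right of $\cI_x$, the map $p\mapsto\mu_p(x)$ is constant. Our main result is the following.

\begin{thm}\label{thmmain}
Let $d\geq2$ and $x\in\R^d\setminus\{0\}$.
\begin{itemize}
\item[(i)] At every point of $\cI_x$, the map $p\mapsto\mu_p(x)$ has a left derivative and a right derivative, and $\partial^+\mu_p(x)\leq\partial^-\mu_p(x)<0$.
\item[(ii)] For every compact interval $J\subset\cI_x$, there is a function $\rho$ tending to $0$ at $0$ such that, for either sign,
$$\forall p,q\in J\qquad\mu_q(x)\leq\mu_p(x)+(q-p)\,\partial^\pm\mu_p(x)+|q-p|\,\rho(|q-p|)\,.$$
\item[(iii)] There is a countable set $\mathcal N_x$ such that $p\mapsto\mu_p(x)$ is differentiable at every point of $]p_c,1[\,\setminus\mathcal N_x$, and its derivative is continuous on this set.
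\end{itemize}
\end{thm}

\noindent By comparison, a Lipschitz function may have no one-sided derivatives on an uncountable set, and its derivative may be continuous nowhere. The proof also gives a result on the fluctuations.

\begin{thm}\label{thmfluct}
Let $d\geq2$, $x\in\R^d\setminus\{0\}$ and $p\in\cI_x$. We have
$$\lim_{n\to\infty}\ \sup_{t}\ \Prb_p\big(D(\widetilde0,\widetilde{nx})=t\big)=0\,.$$
In particular, the variance of $D(\widetilde0,\widetilde{nx})$ tends to infinity.
\end{thm}

\noindent In planar first passage percolation, the divergence of the fluctuations is well known \cite{NP,DHHX}. For $d\geq3$, Nakajima \cite{Nakajima} proved that the non-random fluctuations diverge, but we know of no earlier proof that the variance does; see \cite[Chapter 3]{ADH} for this problem.

Let us describe the strategy. In finite volume, Russo's formula expresses the derivative as the total cost of closing the edges of a geodesic one at a time. A change of $p$ flips many edges at once, and their costs add up if each flip moves the geodesic only near the flipped edge. We must therefore show that the long detours with a bounded excess length cover a vanishing proportion of the geodesic.

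We single out some edges, called switches, whose closing lengthens the geodesic by a fixed amount. Given the geodesic and all the other edges, their states are Bernoulli variables conditioned by upper bounds on their sums over intervals. Because $\sum1/(m\log m)$ diverges, there is a scale $k$ such that the bounds of scale about $k$ are felt with probability $o(1/\log k)$. We can then close many more than $\log k$ switches in a stretch of $k$ steps, and open as many in the next stretch, without moving the geodesic. If long detours were frequent, closing these switches would gain more probability than any power of $k$. This is impossible, because a piece of geodesic is determined by the configuration and by its two ends.

Several tools are borrowed. The combination of Russo's formula with lattice animals comes from \cite{CNN}. The local modifications follow van den Berg and Kesten \cite{BK}; see also Jacquet \cite{Jacquet}, who proved the strict monotonicity of $\mu_p$ below the threshold of oriented percolation. Proposition \ref{propcone} is a version in all dimensions of planar results of Marchand \cite{Marchand} and of Auffinger and Damron \cite{AD}, with a different proof. The exchange of switches is in the spirit of the Mermin--Wagner arguments used in \cite{DEP}.

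We expect that $\mathcal N_x$ can be taken empty, so that $p\mapsto\mu_p(x)$ is of class $C^1$, but we have not been able to prove it. Theorem \ref{thmmain} excludes every failure of this property inside $\cI_x$ except concave corners. It says nothing about the left derivative at the right endpoint of $\cI_x$, and the modulus $\rho$ is not explicit.

Section \ref{secdef} collects definitions and standard estimates. In section \ref{secswitch}, we define the switches and we prove that closed switches are present all along the geodesic. Section \ref{seclong} contains the control of the long detours. The two theorems are proved in section \ref{secconc}.

\section{Definitions and preliminary results}\label{secdef}

We write $\be_1,\dots,\be_d$ for the canonical basis and $B(v,r)$ for the set of the vertices $w$ with $\|w-v\|_\infty\leq r$. For an edge $f$, the box $B(f,r)$ is centred at a fixed endpoint of $f$. A walk is a sequence of neighbouring vertices, and a path is a self-avoiding walk. The configurations $\omega^f$ and $\omega_f$ are obtained from $\omega$ by opening and by closing $f$.

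We fix an interval $J=[p_0,p_1]\subset\,]p_c,1[$. The positive constants $c,C$ may change from line to line and are uniform in $p\in J$. The norm $\mu_p$ has the symmetries of the lattice, it is non-increasing in $p$, and it is continuous in $p$ uniformly on the unit sphere \cite{GMPT}.

\begin{lem}\label{lemknown}
(i) There exists $\beta\geq1$ such that, for $p\in J$, $s\geq1$ and $\|y\|_1\leq s$,
$$\Prb_p(\beta s<D(0,y)<\infty)\leq Ce^{-cs},\qquad\Prb_p(s\leq|\text{cluster of }0|<\infty)\leq Ce^{-cs^{1/d}}.$$
(ii) For $p>p_c$ and $\ep>0$, the probability that $0$ is connected to $y$ and $|D(0,y)-\mu_p(y)|\geq\ep\mu_p(y)$ decays exponentially in $\|y\|_1$.
\end{lem}

\noindent The first bound is \cite[(4.49)]{AP}, in the uniform form stated in \cite[Section 3.1]{CNN}. The second follows from the exponential decay of the radius of a finite cluster \cite[Theorems 8.18 and 8.21]{Grimmett}. The proof of this decay relies on percolation in slabs, or on duality if $d=2$, and is uniform in $p\geq p_0$. Part (ii) is \cite[Theorem 1.2]{GM07}.

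Let $\Pi_n$ be the set of the paths with at most $n$ edges which meet $B(0,n)$.

\begin{lem}[Section 2.3 in \cite{CNN}]\label{lemanimals}
Consider i.i.d.\ variables attached to the edges. Let $s\geq1$ and let $(A_v)_{v\in\Z^d}$ be events of probability at most $q$, such that $A_v$ is determined by the variables in $B(v,s)$. For every $n\geq1$,
$$\E\max_{\pi\in\Pi_n}\sum_{v\in\pi}\ind_{A_v}\leq C(d)\,s^dq^{1/d}\,n\,.$$
\end{lem}

\noindent The lemma is stated in \cite{CNN} for paths starting at $0$. A path of $\Pi_n$ is covered by two such paths of length at most $(d+1)n$.

For $v\in\Z^d$ and an integer $s\geq1$, let $A_s(v)$ be the union of the two following events:
\begin{itemize}
\item the cluster of $v$ has exactly $s$ vertices;
\item there exists $w$ such that $\|w-v\|_1\leq s$, the clusters of $v$ and $w$ have at least $s$ vertices each, and $D(v,w)>\beta s$.
\end{itemize}
The event $A_s(v)$ depends only on the edges of $B(v,Cs)$. By lemma \ref{lemknown}, its probability is at most $C\exp(-cs^{1/d})$. We define
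$$Y(v)=1+\sum_{s\geq1}s\,\ind_{A_s(v)}\,,\qquad Y_f(\omega)=\sum_{v\in f}Y(v)(\omega_f)\,.$$
The variable $Y_f$ does not depend on the state of $f$.

\begin{lem}\label{lemY}
If the cluster of $v$ is finite, it has at most $Y(v)$ vertices. If $v$ is connected to $w$, then $D(v,w)\leq\beta(\|v-w\|_1+Y(v))$. Moreover,
\begin{equation}\label{eqY}
\E_p\max_{\pi\in\Pi_n}\Big(\sum_{v\in\pi}Y(v)^2+\sum_{f\in\pi}Y_f^2\Big)\leq Cn\,.
\end{equation}
\end{lem}

\begin{proof}
The first claim is clear, and it implies the second for a finite cluster. For an infinite cluster, we use that $A_s(v)$ fails for $s=\|v-w\|_1+Y(v)$. By the Cauchy--Schwarz inequality, $Y(v)^2\leq C(1+\sum_ss^4\ind_{A_s(v)})$. We apply lemma \ref{lemanimals} for each $s$ and we sum. The same argument works for $Y_f$, because $\Prb_p(\omega_f\in A)\leq\Prb_p(A)/(1-p_1)$ for every event $A$.
\end{proof}

We shall work with a bounded substitute for $D$. We fix an integer $K>\mu_{p_0}(\be_1)$, so that $K\geq2$ and $\mu_p\leq K\|\cdot\|_1$ for $p\in J$. A \emph{route} to $z\in\Z^d$ consists of a jump from $0$ to a vertex $a$, a walk $\pi$ from $a$ to a vertex $b$, and a jump from $b$ to $z$. Its cost is
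$$K\|a\|_1+|\pi|+K\|z-b\|_1\,.$$
The route is open if $\pi$ is open. Let $T(z)$ be the least cost of an open route to $z$. We have $T(z)\leq K\|z\|_1$, so $T(z)$ depends on finitely many edges. The walk of an optimal route is a path of $\Pi_{K\|z\|_1}$.

\begin{lem}\label{lemT}
Let $p\in J$. As $z\to\infty$, the ratio $(T(z)-\mu_p(z))/\|z\|_1$ tends to $0$ in probability and in $L^1$, and the variables $T(z)-D(\widetilde0,\widetilde z)$ are tight.
\end{lem}

\begin{proof}
Let $n=\|z\|_1$ and $\ep>0$. By lemma \ref{lemknown}, with probability tending to $1$, the finite clusters meeting $B(0,3n)$ have fewer than $\sqrt n$ vertices, and all the connected pairs $a,b\in B(0,3n)$ with $\|a-b\|_1\geq\sqrt n$ satisfy $|D(a,b)-\mu_p(b-a)|\leq\ep n$. The lower bound on $T(z)$ follows from the triangle inequality for $\mu_p$. For the upper bound, we take $a=\widetilde0$ and $b=\widetilde z$, which gives
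$$T(z)\leq D(\widetilde0,\widetilde z)+K\|\widetilde0\|_1+K\|\widetilde z-z\|_1\,.$$
The convergence holds in $L^1$ because the ratio is bounded.

Since $K>\mu_p(\be_1)$, lemma \ref{lemknown} (ii) and the Borel--Cantelli lemma show that
$$V_y=\sup_{a\in\cC}\big(D(\widetilde y,a)-K\|a-y\|_1\big)$$
is almost surely finite. Its law does not depend on $y\in\Z^d$. With probability tending to $1$, an optimal route runs in $\cC$, since otherwise it would cost at least $K(n-\sqrt n)$. In that case $D(\widetilde0,\widetilde z)\leq T(z)+V_0+V_z$.
\end{proof}

\begin{lem}[Repair of a route]\label{lemrepair}
Almost surely, for every route to $z$,
$$T(z)\leq(\text{cost of the route})+C\sum_fY_f\,,$$
where the sum runs over the steps of the route along closed edges.
\end{lem}

\begin{proof}
We may assume that there is a closed step. We cut the walk at its closed steps and we keep the pieces which lie in $\cC$. By lemma \ref{lemY}, the ends of a discarded piece are at distance at most $Y_f$, where $f$ is a closed step adjacent to the piece. Hence the displacement across a maximal discarded part of the walk is at most $3\sum Y_f$, the sum being over the closed steps of that part. If this part lies between two kept pieces, lemma \ref{lemY} joins them by an open path of length at most $4\beta\sum Y_f$. Otherwise, we absorb it in one of the jumps, at a cost of at most $3K\sum Y_f$.
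\end{proof}

\section{Switches}\label{secswitch}

From now on, $x$ is fixed and $J\subset\cI_x$. Except in subsection \ref{seccone}, we write $z=\lfloor nx\rfloor$ and $T=T(z)$. The words ``for $n$ large'' always refer to a threshold which is uniform in $p\in J$.

\subsection{Definition of the switches}

Let $\Delta\geq2$ be an even integer. The constants $c,C$ do not depend on $\Delta$. We partition $\Z^d$ into the \emph{cells} $v+[-2\Delta,2\Delta[^d$, $v\in4\Delta\Z^d$.

\begin{defn}
The \emph{switch} of the cell centred at $v$ is the edge $e=\langle v,v+\be_1\rangle$. Its \emph{bypass} $U_e$ is the path from $v$ to $v+\be_1$ made of $\Delta/2$ steps $\be_2$, one step $\be_1$ and $\Delta/2$ steps $-\be_2$.
\end{defn}

\noindent The bypass has length $1+\Delta$ and stays at distance at least $2$ from the boundary of its cell. Let $\Lambda$ be the union of the cells meeting $B(0,n^2)$. We define a finite graph $H(\omega)$ on $\Lambda\cup\{\mathsf s,\mathsf t\}$. Its edges are:
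\begin{itemize}
\item the open edges, with length $1$;
\item the closed switches whose bypass is open, with length $1+\Delta$;
\item the jumps $\langle\mathsf s,a\rangle$ and $\langle b,\mathsf t\rangle$, with lengths $K\|a\|_1$ and $K\|z-b\|_1$.
\end{itemize}
For $n$ large, the distance from $\mathsf s$ to $\mathsf t$ is $T$. To break ties, we number once and for all the lattice edges and the jumps, each switch coming after the edges of its bypass. The \emph{weight} of the $j$-th edge is its length plus $2^{-j}$. Paths with different edge sets have different weights, and the weight of a path exceeds its length by less than $1$. The \emph{geodesic} between two connected vertices of $H$ is the unique lightest path between them. A subpath of a geodesic is a geodesic. A geodesic never contains a whole bypass, because the switch would then be available and lighter.

Let $\gamma$ be the geodesic from $\mathsf s$ to $\mathsf t$. We index its edges by the \emph{positions} $0,\dots,N+1$, where $0$ and $N+1$ are the jumps. Let $\og$ be the open lattice walk obtained by removing the jumps and replacing each closed switch by its bypass. It is the walk of an optimal route, so it is a path of $\Pi_{Cn}$, and $N\leq Cn$.

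A position is \emph{active} if its edge is a switch with an open bypass. We set $\xi_i=1$ if the edge at position $i$ is a closed switch, and $\xi_i=0$ otherwise. For a set $L$ of positions, we write $S_L=\sum_{i\in L}\xi_i$, and $S$ denotes the total sum. The \emph{frame} is the data of $\gamma$ and of the states of all the edges, except those at the active positions.

An \emph{excursion} over an interval $L$ of positions is a path of $H$ which joins the two ends of $\gamma|_L$ and has no other vertex and no edge in common with $\gamma$. The excursions and their weights are determined by the frame. Let $b_L$ be the largest integer $b$ such that the weight of $\gamma|_L$ at $\xi=0$, plus $\Delta b$, is less than the weight of every excursion over $L$. We set $b_L=\infty$ if there is no excursion. If $i$ is not active, we redefine $b_{\{i\}}=0$.

\begin{lem}\label{lemlaw}
Let $\kappa=(1-p)/p$. Given the frame, the law $\nu$ of $\xi$ is proportional to $\kappa^{S}$ on the set
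$$\cA=\big\{\,\xi\in\{0,1\}^{\{0,\dots,N+1\}}\;:\;S_L\leq b_L\text{ for every interval }L\,\big\}\,.$$
\end{lem}

\begin{proof}
Closing the switch at an active position increases its weight by $\Delta$ and changes nothing else in $H$. Every other path from $\mathsf s$ to $\mathsf t$ is made of edges of $\gamma$ and of excursions. Hence $\gamma$ is the geodesic if and only if each excursion is heavier than the part of $\gamma$ that it spans.
\end{proof}

An interval $L$ is \emph{tight} if $S_L\geq b_L$. A position $i$ is \emph{free} if $\xi_i=0$ and no tight interval contains $i$. For $\xi\in\cA$, this means that $\xi+\ind_i\in\cA$, where $\ind_i$ is the indicator of $\{i\}$. Let $F_L$ be the number of free positions in $L$, and let $F$ be their total number. The set $\cA$ is decreasing, and $\nu(\xi+\ind_i)=\kappa\nu(\xi)$ when $i$ is free. Therefore, for every function $g$,
\begin{equation}\label{eqbalance}
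\nu\Big[\sum_{i\in L}\xi_i\,g(\xi-\ind_i)\Big]=\kappa\,\nu\big[F_L\,g(\xi)\big]\,.
\end{equation}
Given $k\geq1$, we cut $\{1,\dots,N\}$ into consecutive intervals of $2k$ positions and we discard the remainder. The two halves of such an interval are called \emph{blocks}, and each is the \emph{partner} of the other. The partner of $I$ is denoted by $I'$.

\subsection{Exclusion of the oriented stretches}\label{seccone}

A geodesic made of long oriented stretches would contain few closed switches. The next proposition will rule this out when $p\in\cI_x$.

\begin{prop}\label{propcone}
Let $p\in J$ and let $\varphi$ be a linear form such that $\varphi\leq\mu_p$ and $\max_i|\varphi(\be_i)|>1$. There is no $y\neq0$ such that $\varphi(y)=\mu_p(y)=\|y\|_1$.
\end{prop}

\begin{proof}
Suppose that $y$ exists. By symmetry, we may assume that its coordinates are non-negative and that $y_1>0$. We may also replace each $\varphi(\be_i)$ by its absolute value, since this keeps $\varphi\leq\mu_p$ and does not decrease $\varphi(y)$. We choose $v\in\Z^d$ with non-negative coordinates such that $v_1\geq4$ and $\varphi(v)\geq\|v\|_1+3$. A step $-\be_i$ is called backward, and the level of a vertex is its first coordinate. Let $\sigma$ be a path from $0$ to $v$ of length $\|v\|_1+2$ which starts with the steps $\be_1,\be_2,\be_1,-\be_2,\be_1$ and ends with a step $\be_1$. Its interior vertices have levels strictly between $0$ and $v_1$. In either direction, it contains a backward step.

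Let $\ep\in\,]0,1[$. The constants below depend on $y$ and $v$, but not on $\ep$. By lemma \ref{lemT},
$$\E T(\lfloor ny\rfloor+\lfloor\ep n\rfloor v)-\E T(\lfloor ny\rfloor)\geq\ep n\,\varphi(v)-o(n)\,.$$
For $n$ large, there is thus a point $z=\lfloor ny\rfloor+jv$, $0\leq j<\lfloor\ep n\rfloor$, such that
\begin{equation}\label{eqincr}
\E T(z+v)-\E T(z)\geq\|v\|_1+5/2\,.
\end{equation}
As $\mu_p(y)=\|y\|_1$, both $\E T(z)-\|z\|_1$ and $\E T(z+v)-\|z+v\|_1$ are at most $C\ep n$. We select optimal routes by a deterministic rule. The cost of a route to $z$ is at least $\|z\|_1$, plus the number of its backward steps, plus the $\ell^1$ length of its jumps. For the optimal routes to $z$ and to $z+v$, the last two quantities have therefore an expectation at most $C\ep n$.

Let $\pi$ be the walk of the optimal route to $z$, going from $a$ to $b$. A \emph{crossing} at level $t$ is a vertex $w$ of level $t$ such that $\pi$ uses the edge $\langle w,w+\be_1\rangle$. A level $t\in\{0,\dots,z_1-1\}$ is \emph{simple} if $a_1\leq t<b_1$ and there is exactly one crossing at level $t$. The expected number of non-simple levels, and of crossings at these levels, is at most $C\ep n$.

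For each $t$, we build a configuration $\omega^t$ by inserting a slab in $\omega$. The edges whose endpoints have level at most $t$ keep their state. For every other edge $f$, the edge $f+v$ receives the state $\omega(f)$. The remaining edges take their state from an independent configuration $\omega^*$. The law of $\omega^t$ is $\Prb_p$. We set
$$X_t=T(z+v)(\omega^t)-T(z)(\omega)\,,\qquad Z(w)=\sum_{f\in w+\sigma}Y_f(\omega^{w_1})\,.$$
Let us translate by $v$ the parts of $\pi$ above level $t$, and insert $w+\sigma$ at each crossing $w$ of level $t$. We get a route to $z+v$ whose edges are open in $\omega^t$, except possibly the inserted ones. By lemma \ref{lemrepair},
\begin{equation}\label{eqXt}
X_t\leq C\,\ind_{t\text{ is not simple}}+C\sum_{w\text{ crossing at level }t}Z(w)\,.
\end{equation}
The events $A_s(\cdot)$ which enter $Z(w)$ depend only on $(\omega,\omega^*)$ in $B(w,Cs)$. The proof of \eqref{eqY} thus gives $\E\sum_{w\in\pi}Z(w)^2\leq Cn$.

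We say that $t$ is \emph{slow} if it is simple and $X_t>\|v\|_1+2$. Let $w$ be the crossing at a slow level $t$. We modify $\omega^t$ by opening $w+\sigma$ and by closing the other edges at its interior vertices. This affects only the inserted slab. The route built above becomes open, and it is cheaper than every open route of $\omega^t$. After the modification, the optimal route to $z+v$ must therefore use an edge of $w+\sigma$. Either its walk has an end in $w+\sigma$, or it runs through $w+\sigma$ and makes a backward step there. The modification changes a bounded number of edges, hence
$$\Prb(t\text{ is slow})\leq C\sum_{w:\,w_1=t}\Prb_p\left(\begin{array}{c}\text{the walk of the optimal route to $z+v$ has}\\ \text{an end or a backward step in $w+\sigma$}\end{array}\right).$$
Summing over $t$, the expected number of slow levels is at most $C\ep n$ for $n$ large. At a simple level which is not slow, we have $X_t\leq\|v\|_1+2$. Using \eqref{eqincr}, \eqref{eqXt} and the Cauchy--Schwarz inequality, we obtain
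$$\frac{z_1}2\leq\sum_{t=0}^{z_1-1}\E\big(X_t-\|v\|_1-2\big)\leq C\ep n+C\sqrt{\ep n}\,\sqrt n\,.$$
As $z_1\geq ny_1-1$, this is false for $\ep$ small and $n$ large.
\end{proof}

\subsection{Construction of the closed switches}

\begin{prop}\label{propdense}
Let $\Delta$ be fixed and let $\eta>0$. There exist $\delta\in\,]0,1[$ and $k_0$ such that, for $n$ large, $p\in J$ and $k\geq k_0$,
$$\E_p\big|\{\text{blocks }I:\,S_I<\delta k\}\big|\leq\eta\,\frac nk\,,\qquad\Prb_p(S<\delta n)\leq\eta\,.$$
\end{prop}

\begin{proof}
A position in $\{1,\dots,N\}$ is \emph{$h$-far} if no closed switch of $\gamma$ lies within $h$ positions of it. We claim that, for every $\eta>0$, there exists $h$ such that, for $n$ large and $p\in J$,
\begin{equation}\label{eqfar}
\E_p|\{h\text{-far positions}\}|\leq\eta n\,.
\end{equation}
The proposition follows from this claim. Indeed, if $k\geq8h$ and $S_I<k/(12h)$, then half of the positions of $I$ are $h$-far. Moreover, $(2h+1)S$ is at least the number of positions in $\{1,\dots,N\}$ which are not $h$-far. Finally, $T\geq K(\|z\|_1-|\og|)$, so lemma \ref{lemT} at $p_0$ and the monotonicity of $T$ show that $(1+\Delta)N\geq|\og|\geq cn$ with probability tending to $1$.

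By compactness, it is enough to prove \eqref{eqfar} for $p$ in a neighbourhood of a given $p_*\in J$. This neighbourhood may depend on $\eta$.

\medskip\noindent\emph{Step 1: most pieces of $\og$ can be shortened.}
Let $\mu=\mu_{p_*}$ and let $\varphi\leq\mu$ be a linear form with $\varphi(x)=\mu(x)$. Since $\mu(x)>\|x\|_1$, proposition \ref{propcone} applies. By compactness of the sphere, there exists $c_*>0$ such that
\begin{equation}\label{eqgap}
\forall y\in\R^d\qquad\big(\mu(y)-\|y\|_1\big)+\big(\mu(y)-\varphi(y)\big)\geq c_*\|y\|_1\,.
\end{equation}
Let $\ep>0$. We restrict $p$ to a closed neighbourhood of $p_*$ in $J$ on which $|\mu_p-\mu|\leq\ep\|\cdot\|_1$. We cut $\og$ into pieces of $r$ steps, we discard the remainder, and we denote by $y_j$ the displacement of the $j$-th piece.

Consider the event that some $w$ satisfies $D(v,w)\leq r$ and $\mu(w-v)>(1+2\ep)r$. It is increasing and depends only on $B(v,r)$. By lemma \ref{lemknown} (ii) at the upper end of the neighbourhood, its probability is exponentially small in $r$. By lemma \ref{lemanimals}, for $r$ large, the expected number of pieces with $\mu(y_j)>(1+2\ep)r$ is at most $\ep n/r$. The other pieces satisfy $r-\varphi(y_j)\geq-2\ep r$, and all the pieces satisfy $r-\varphi(y_j)\geq-Kr$. Since $\varphi\leq K\|\cdot\|_1$, we have also
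$$\sum_j\big(r-\varphi(y_j)\big)\leq T-\varphi(z)+Kr\,.$$
By lemma \ref{lemT} at the lower end of the neighbourhood, the right-hand side has expectation at most $C\ep n$ for $n$ large. Thus $\E_p\sum_j(r-\varphi(y_j))^+\leq C\ep n$. Apart from an expected number $C\sqrt\ep\,n/r$ of them, the pieces therefore satisfy
$$\mu(y_j)\leq(1+2\ep)r\,,\qquad\varphi(y_j)\geq(1-\sqrt\ep)r\,.$$
For such a piece, \eqref{eqgap} gives $(1+c_*)\|y_j\|_1\leq(1+4\ep+\sqrt\ep)r$. If $\ep$ is small and $r$ is large, this implies
$$r-\|y_j\|_1>(8\Delta+1)^d\,.$$
A piece satisfying this last inequality is called \emph{slack}. We fix $\ep$ and $r$ so that the pieces which are not slack have an expected total length at most $\eta n/2$.

\medskip\noindent\emph{Step 2: the modification.}
In this step, $C_r$ denotes constants depending on $r$ and $\Delta$, but not on $h$. Consider a slack piece which starts at $v$ and contains the edge at an $h$-far position. Let $B$ be the union of the cells meeting $B(v,r)$, and let $a,b$ be the first and last vertices of $\og$ in $B$. We discard the piece if $B$ contains an end of $\og$; this concerns at most $C_r$ pieces. We also discard it if $D(a,b)>h/2$. For $h$ large, lemma \ref{lemY} then gives $Y(a)\geq h/(4\beta)$, so this concerns an expected number at most $C_rn/h^2$ of pieces.

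For a remaining piece, $a$ and $b$ are distinct boundary vertices of $B$. They belong to no bypass, so they are vertices of $\gamma$. The $h/2$ positions which follow $b$ carry no closed switch. Since the piece lies between $a$ and $b$, we have $D(a,b)>\|a-b\|_1+(8\Delta+1)^d$.

There is a path $\sigma\subset B$ from $a$ to $b$ which contains a bypass and satisfies $|\sigma|<D(a,b)$. To build it, let $B'=B\cap B(a,4\Delta)$ and let $e$ be the switch of the cell of $a$. We follow a shortest lattice path from $b$ to $a$ until its first vertex $b'$ in $B'$. This is a boundary vertex of $B'$ distinct from $a$. The box $B'$ deprived of the interior vertices of $U_e$ is $2$-connected. By Menger's theorem, it contains two disjoint paths from $\{a,b'\}$ to the endpoints of $e$. Together with $U_e$ and the path from $b'$ to $b$, they form $\sigma$.

Let $\omega'$ be obtained by opening $\sigma$ and by closing the other edges at its interior vertices. The parts of $\gamma$ before $a$ and after $b$ are not affected, so $T(\omega')<T(\omega)$. Hence $\og(\omega')$ uses an edge of $\sigma$. Suppose that it has no end in $B$. Then it runs through the whole of $\sigma$. It does so from $a$ to $b$, because in $H(\omega)$ the vertex $a$ is closer than $b$ to $\mathsf s$, and $b$ is closer than $a$ to $\mathsf t$. The part of $\gamma(\omega')$ after $b$ is a path of $H(\omega)$, where its weight is not larger. By uniqueness, it coincides with the part of $\gamma(\omega)$ after $b$. As a geodesic contains no whole bypass, $\gamma(\omega')$ uses the closed switch $e$.

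We have shown that, in $\omega'$, the box $B$ contains either an end of $\og$, or a closed switch of $\gamma$ with no other closed switch in the next $h/2$ positions. In any configuration, at most $C_r(n/h+1)$ boxes $B$ have this property. The map which sends $\omega$ and the piece to $(\omega',B)$ is at most $C_r$ to one, and it changes probabilities by a factor at most $C_r$. Altogether,
$$\E_p|\{h\text{-far positions}\}|\leq\eta n/2+C_r(n/h+1)\,,$$
and \eqref{eqfar} holds for $h$ large.
\end{proof}

\section{Control of the long detours}\label{seclong}

By \eqref{eqbalance}, the variables $S_I$ and $\kappa F_I$ have the same mean under $\nu$. We prove that they are close to each other in most blocks.

\begin{prop}\label{propkey}
Let $\Delta$ be fixed, $\eta\in\,]0,1[$ and $k_0\geq1$. There exists $k_1$ such that, for $n$ large and for each $p\in J$, one can find $k\in[k_0,k_1]$ for which
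$$\E_p\sum_{\text{blocks }I}|\kappa F_I-S_I|\leq C\eta n\,.$$
\end{prop}

We first choose the scale. Let $\delta$ be given by proposition \ref{propdense} for this $\eta$. We increase $k_0$ so that this proposition applies, and we set $\ep=\eta^4\delta^2$. For an integer $m\geq2$, we define
$$\ell_m=(m!)^6,\qquad\ell=\ell_m,\qquad k=m^4\ell,\qquad u=\big\lceil\ep^{-1/2}\,m\log m\big\rceil\,.$$
We have $\ell_{m+1}\geq m^2k$ and $\log k\leq Cm\log m$. We choose $m_0$ such that, for $m\geq m_0$ and $p\in J$,
\begin{equation}\label{eqm0}
k\geq k_0\,,\qquad\frac1{m^2}\leq\frac{\ep}{m\log m}\,,\qquad u(2\kappa\ell+1)\leq\frac{\eta k}2\,.
\end{equation}
Let $\lambda(i)$ be the smallest cardinality of a tight interval containing $i$, with $\lambda(i)=\infty$ if there is none. The sets $\{i:\ell_m<\lambda(i)\leq\ell_{m+1}\}$, $m\geq2$, are disjoint, and there are at most $Cn$ positions. The series $\sum1/(m\log m)$ diverges. Hence there exists $m_1$, independent of $n$ and $p$, such that some $m\in[m_0,m_1]$ satisfies
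\begin{equation}\label{eqscale}
\E_p\big|\{i:\ell_m<\lambda(i)\leq\ell_{m+1}\}\big|\leq\frac{\ep n}{m\log m}\,.
\end{equation}
We fix such an $m$, and we set $k_1=m_1^4\ell_{m_1}$.

A position $i$ of a block $I$ is \emph{locally free} if $\xi_i=0$ and $i$ belongs to no tight interval $L\subset I$ with $|L|\leq\ell$. Such a position is active. Let $G_I\geq F_I$ be the number of locally free positions in $I$. Given the frame, $G_I$ depends only on $\xi|_I$, and it varies by at most $2\ell$ when one coordinate is changed.

Given the frame and a block $I$, we define a killed Markov kernel $Q_I$ on $\cA$. From $\xi$, we choose uniformly and independently a locally free position $i\in I$ and a position $j\in I'$ with $\xi_j=1$, and we move to $\xi+\ind_i-\ind_j$. The chain is killed if no choice is possible or if the new state is not in $\cA$. The next lemma says that the measure
$$\pi_I(\xi)=\nu(\xi)\,G_IS_{I'}/k^2$$
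is almost invariant. We write $\|\cdot\|$ for the $\ell^1$ norm of a signed measure.

\begin{lem}[Exchange of switches]\label{lemexchange}
We have
$$\E_p\sum_I\|\pi_IQ_I-\pi_I\|\leq C\,\frac{\ep}{m\log m}\,\frac nk\,.$$
\end{lem}

\begin{proof}
Let $\cM_I$ be the set of the triples $(\xi,i,j)$ such that $\xi\in\cA$, $i\in I$ is locally free, $j\in I'$ and $\xi_j=1$. We call them moves, and we give each of them the mass $\nu(\xi)/k^2$. The total mass is at most $1$, and the moves starting at $\xi$ have mass $\pi_I(\xi)$. A move is \emph{allowed} if $\xi+\ind_i-\ind_j\in\cA$. Reversing the moves is a bijection between the allowed moves of $\cM_I$ and those of $\cM_{I'}$, and it preserves the mass.

Let $(\xi,i,j)\in\cM_I$ be a move which is not allowed. In the configuration $\xi-\ind_j\in\cA$, the position $j$ is free, and the position $i$ is locally free but not free. We set
$$X_I=(G_I-F_I)\,\ind_{F_{I'}>0}\,,\qquad\alpha_I=\frac\kappa k\,\nu[X_I+X_{I'}]\,.$$
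Since $\nu(\xi)=\kappa\nu(\xi-\ind_j)$, the moves of $\cM_I\cup\cM_{I'}$ which are not allowed have a total mass at most $\alpha_I$. By the bijection, $\pi_IQ_I(\xi)$ is the mass of the allowed moves of $\cM_{I'}$ which start at $\xi$. Therefore
$$\|\pi_IQ_I-\pi_{I'}\|\leq\alpha_I\,.$$

We have $\pi_I-\pi_{I'}=W\nu$, where $W=(G_IS_{I'}-G_{I'}S_I)/k^2$. A move changes $W$ by at most $C\ell/k=Cm^{-4}$. Let $g=\max(-1,\min(1,m^2W))$. A move changes $g$ by at most $Cm^{-2}$. Pairing each allowed move with its reverse, we get
$$\nu[Wg]=\pi_I[g]-\pi_{I'}[g]\leq Cm^{-2}+\alpha_I\,.$$
As $|W|\leq m^{-2}+Wg$, we conclude that
\begin{equation}\label{eqTV}
\|\pi_IQ_I-\pi_I\|\leq2\alpha_I+Cm^{-2}\,.
\end{equation}

It remains to bound $\sum_IX_I$. A position $i$ counted by $X_I$ has $\lambda(i)<\infty$, and there are three cases.
\begin{itemize}
\item If $\lambda(i)\leq\ell$, then $i$ is within distance $\ell$ of an end of $I$. There are at most $Cn\ell/k$ such positions.
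\item The positions with $\ell<\lambda(i)\leq\ell_{m+1}$ are controlled by \eqref{eqscale}.
\item If $\lambda(i)>\ell_{m+1}$, consider the connected component of $i$ in the union of the tight intervals. It has more than $\ell_{m+1}$ elements, and it misses a free position of $I'$. Thus $i$ is within distance $2k$ of one of its ends. There are at most $Cn/\ell_{m+1}$ such components, hence at most $Cnk/\ell_{m+1}$ such positions.
\end{itemize}
By \eqref{eqm0}, we obtain $\E_p\sum_IX_I\leq C\ep n/(m\log m)$. We finish by summing \eqref{eqTV} over the blocks, whose number is at most $Cn/k$.
\end{proof}

A block $I$ is \emph{hot} if $\kappa G_I\geq S_I+\eta k$. In each hot block, independently, we run the following procedure. Starting from $\xi^0=\xi$, we obtain $\xi^{t+1}$ from $\xi^t$ by closing the switch at a uniformly chosen locally free position of $I$, for $0\leq t<u$. By \eqref{eqm0},
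\begin{equation}\label{eqhot}
\kappa\,G_I(\xi^t)\geq S_I(\xi^{t+1})+\frac{\eta k}2\geq\Big(1+\frac\eta2\Big)S_I(\xi^{t+1})\,,\qquad0\leq t<u\,.
\end{equation}
In particular, the procedure is well defined. The hot block $I$ is \emph{successful} if, after closing these $u$ switches in $\omega$, the path $\gamma|_I$ is still the geodesic between its two ends.

\begin{lem}[Entropy of the successful blocks]\label{lementropy}
For $n$ large, the expected number of successful blocks is at most $C\eta n/k$.
\end{lem}

\begin{proof}
Let $\cS$ be the set of the successful blocks. Let $\omega'$ be obtained from $\omega$ by closing the chosen switches in all of them. Closing active switches outside a block $I$ does not change the weight of $\gamma|_I$ and makes no path lighter. Hence, for every $I\in\cS$, the path $\gamma|_I$ is the geodesic between its ends in $H(\omega')$.

The \emph{skeleton} is the list of the ends of the paths $\gamma|_I$ for all the blocks $I$, together with the set $\cS$. For $n$ large, the number of possible skeletons is at most
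$$(Cn)^{d+1}\big(2(2k+1)^d\big)^{Cn/k}\leq\exp\Big(C\,\frac nk\log k\Big)\,.$$
We identify a configuration with its restriction to $\Lambda$, so that $\Prb_p(\omega')=\kappa^{u|\cS|}\,\Prb_p(\omega)$. By \eqref{eqhot}, the probability of observing a given $\omega$, a given set $\cS$ and given sequences of closings in the blocks of $\cS$ is at most
$$\Prb_p(\omega)\prod_{I\in\cS}\prod_{t<u}\frac1{G_I(\xi^t)}\leq\Big(1+\frac\eta2\Big)^{-u|\cS|}\,\Prb_p(\omega')\prod_{I\in\cS}\prod_{t<u}\frac1{S_I(\xi^{t+1})}\,.$$
Let us fix $\omega'$ and the skeleton. They determine the paths $\gamma|_I$, $I\in\cS$, and the closed switches on these paths, hence the numbers $S_I(\xi^{t+1})=S_I(\xi^u)-(u-t-1)$. Undoing the closings one at a time, we see that there are at most $\prod_{I\in\cS}\prod_{t<u}S_I(\xi^{t+1})$ possible families of sequences. Each family determines $\omega$. Summing over the sequences, then over $\omega'$, then over the skeletons, we get, for every $g\geq0$,
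$$\Prb(|\cS|\geq g)\leq\exp\Big(C\,\frac nk\log k\Big)\Big(1+\frac\eta2\Big)^{-ug}\,.$$
This is at most $e^{-n/k}$ for $g=C'(n/k)\log k/(\eta u)$, where $C'$ is a large constant. Finally, $\log k/(\eta u)\leq C\sqrt\ep/\eta\leq C\eta$.
\end{proof}

\begin{proof}[Proof of proposition \ref{propkey}]
We fix the frame and a block $I$. Since $Q_I$ does not increase the norm, the mass lost by the chain started from $\pi_I$ during its first $u$ steps is at most
$$\|\pi_IQ_I^u-\pi_I\|\leq u\,\|\pi_IQ_I-\pi_I\|\,.$$
Suppose that $I$ is hot in the initial state. As $G_I$ depends only on $\xi|_I$, we can couple the chain with the closing procedure so that they agree on $I$ until the chain is killed. If the chain survives $u$ steps, its final state is in $\cA$, so $\gamma|_I$ is a geodesic in the corresponding configuration. It remains one when we close again the switches of $I'$ that the chain has opened. Thus $I$ is successful.

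If $I$ is hot and $S_{I'}\geq\delta k$, then $G_IS_{I'}/k^2\geq\eta\delta/\kappa$. By lemma \ref{lemexchange}, the expected number of hot blocks which are not successful and satisfy $S_{I'}\geq\delta k$ is at most
$$\frac{\kappa u}{\eta\delta}\,C\,\frac{\ep}{m\log m}\,\frac nk\leq C\,\frac{\sqrt\ep}{\eta\delta}\,\frac nk=C\eta\,\frac nk\,.$$
Together with proposition \ref{propdense} and lemma \ref{lementropy}, this shows that the expected number of hot blocks is at most $C\eta n/k$. Since $\nu[\kappa F_I-S_I]=0$ and $F_I\leq G_I\leq k$, we obtain
$$\E_p\sum_I|\kappa F_I-S_I|=2\,\E_p\sum_I(\kappa F_I-S_I)^+\leq2\,\E_p\sum_I\big(\eta k+\kappa k\,\ind_{I\text{ is hot}}\big)\leq C\eta n\,.\qedhere$$
\end{proof}

\begin{cor}\label{cortight}
Let $\Delta$ be fixed and let $\eta>0$. There exists $R_0$ such that, for $n$ large and $p\in J$, the union of the tight intervals with at least $R_0$ elements has an expected cardinality at most $\eta n$.
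\end{cor}

\begin{proof}
Let $\eta'\in\,]0,1[$, and let $\delta,k_0$ be given by proposition \ref{propdense} for $\eta'$. We apply proposition \ref{propkey} with $\eta'\delta$ in place of $\eta$. A block with $F_I=0$ satisfies $S_I<\delta k$ or $|\kappa F_I-S_I|\geq\delta k$. The expected number of these blocks is thus at most $C\eta'n/k$. If a tight interval $L$ has at least $R_0=10k_1$ elements, each of its positions is within distance $4k$ of a block $I\subset L$, and this block has $F_I=0$. The union in the statement has therefore an expected cardinality at most $C\eta'n$.
\end{proof}

We now pass from the switches to arbitrary edges. Let
$$\nabla_f=T(\omega_f)-T(\omega^f)\geq0\,.$$
By lemma \ref{lemrepair}, we have $\nabla_f\leq CY_f$. The edge $f$ is \emph{$R$-local} if the paths $\og(\omega^f)$ and $\og(\omega_f)$ are equal, or if one is obtained from the other by replacing a subpath contained in $B(f,R)$ by another path in $B(f,R)$ with the same ends. Neither this property nor $\nabla_f$ depends on the state of $f$. If $f\notin\og(\omega^f)$, closing $f$ does not affect $\gamma(\omega^f)$, so $f$ is $R$-local and $\nabla_f=0$.

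\begin{prop}[Locality]\label{proplocal}
Let $\eta>0$. There exist $\Delta$ and $R$ such that, for $n$ large and $p\in J$,
$$\E_p\big|\{f\in\og:\,f\text{ is not $R$-local}\}\big|\leq\eta n\,.$$
\end{prop}

\begin{proof}
By \eqref{eqY}, the expected number of edges $f\in\og$ with $\nabla_f\geq\Delta$ is at most $Cn/\Delta^2$. We fix $\Delta$ so that this is at most $\eta n/3$. Let $R_0$ be given by corollary \ref{cortight} for $\eta/(3+3\Delta)$.

Let $f\in\og$ with $\nabla_f\leq\Delta-1$. Since $\og$ is self-avoiding, closing $f$ removes or lengthens exactly one edge $g$ of $\gamma$. This edge is either $f$ or the closed switch whose bypass contains $f$. Let $\gamma'=\gamma(\omega_f)$. Let $a$ be the last vertex of $\gamma'$ which lies on $\gamma$ before $g$, and let $b$ be the next vertex of $\gamma'$ which lies on $\gamma$. By uniqueness of the geodesics, $\gamma'$ coincides with $\gamma$ before $a$ and after $b$. Between $a$ and $b$, it is not the edge $g$, because $\nabla_f<\Delta$. It is therefore an excursion in $H(\omega)$ over an interval $L$ containing the position of $g$. Its length exceeds that of $\gamma|_L$ by $\nabla_f$, so its weight exceeds that of $\gamma|_L$ by less than $\Delta$. Hence $L$ is tight.

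If $|L|<R_0$ and $L$ contains no jump, then $f$ is $R$-local for $R=2(1+\Delta)(R_0+1)$. Otherwise, the position of $g$ is counted in corollary \ref{cortight}, or it is within distance $R_0$ of an end of $\gamma$. Each position accounts for at most $1+\Delta$ edges $f$, and the result follows.
\end{proof}

\section{Conclusion}\label{secconc}

\subsection{Differentiability: proof of theorem \ref{thmmain}}

By Russo's formula,
$$\theta_n(p):=\frac1n\,\frac{d}{dp}\,\E_pT=-\frac1n\sum_f\E_p\nabla_f=-\frac1{np}\,\E_p\sum_{f\in\og}\nabla_f\,.$$
Inequality \eqref{eqY} gives $\theta_n\geq-C$. If $e$ is a closed switch of $\gamma$, then $\nabla_e\geq\Delta$. Proposition \ref{propdense} with $\Delta=2$ thus gives $\theta_n\leq-c$ on $J$ for $n$ large.

Let $\eta\in\,]0,1[$, and let $\Delta,R$ be given by proposition \ref{proplocal}. We claim that, for $n$ large and $p,q\in J$ with $|q-p|R^d\leq\eta$,
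\begin{equation}\label{eqtangent}
\E_qT\leq\E_pT+(q-p)\,n\,\theta_n(p)+C\sqrt\eta\,|q-p|\,n\,.
\end{equation}
Let $\omega$ have law $\Prb_p$. We mark the edges independently with a probability $\alpha\leq C|q-p|$ specified below. An edge $f$ is \emph{isolated} if no other marked edge meets $B(f,4R)$. This fails with probability at most $C\alpha R^d\leq C\eta$. The boxes $B(f,R)$ of the isolated marked edges are disjoint, so the corresponding replacements in $\og=\og(\omega)$ can be made simultaneously.

Suppose that $q<p$. We take $\alpha=(p-q)/p$ and we close the marked edges. The new configuration $\omega'$ has law $\Prb_q$. For each marked edge $f\in\og$ which is isolated and $R$-local, we make the replacement that leads from $\og$ to $\og(\omega_f)$. It increases the cost by $\nabla_f$. The closed steps of the resulting route in $\omega'$ are marked edges of $\og$ which belong to
$$\mathcal B=\{f\in\og:\,f\text{ is not isolated or not $R$-local}\}\,.$$
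We apply lemma \ref{lemrepair} in $\omega'$. The mark of $f$ is independent of the triple formed by $\omega$, the event $\{f\in\mathcal B\}$ and $Y_f(\omega')$. Therefore
$$\E_qT\leq\E_pT+\alpha\,\E_p\sum_{f\in\og}\nabla_f+C\alpha\,\E\sum_{f\in\mathcal B}Y_f(\omega')\,.$$
The second term is $(q-p)n\theta_n(p)$. We have $\E|\mathcal B|\leq C\eta n$. By the Cauchy--Schwarz inequality and \eqref{eqY} at the parameter $q$, the last expectation is at most $C\sqrt\eta\,n$. This proves \eqref{eqtangent} for $q<p$.

Suppose that $q>p$. We take $\alpha=(q-p)/(1-p)$ and we open the marked edges. For each marked edge $f$ which is closed in $\omega$, isolated and $R$-local, we make the replacement that leads from $\og$ to $\og(\omega^f)$. It decreases the cost by $\nabla_f$, and the resulting route is open in the new configuration. Hence
$$\E_qT\leq\E_pT-(q-p)(1-C\eta)\sum_f\E_p\big[\nabla_f\,\ind_{f\text{ is $R$-local}}\big]\,.$$
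By the Cauchy--Schwarz inequality, \eqref{eqY} and proposition \ref{proplocal},
$$\sum_f\E_p\big[\nabla_f\,\ind_{f\text{ is not $R$-local}}\big]=\frac1p\,\E_p\sum_{f\in\og}\nabla_f\,\ind_{f\text{ is not $R$-local}}\leq C\sqrt\eta\,n\,.$$
This completes the proof of \eqref{eqtangent}.

For each $p\in J$, let $\theta(p)\in[-C,-c]$ be a limit point of $(\theta_n(p))_n$. We divide \eqref{eqtangent} by $n$ and we use lemma \ref{lemT}. As $\eta$ is arbitrary and $C$ does not depend on it, there is a non-decreasing function $\rho$ tending to $0$ at $0$ such that
\begin{equation}\label{eqsemi}
\forall p,q\in J\qquad\mu_q(x)\leq\mu_p(x)+\theta(p)(q-p)+|q-p|\,\rho(|q-p|)\,.
\end{equation}
Applying this inequality at both points, we get, for $p<q$,
\begin{equation}\label{eqslopes}
\theta(q)-\rho(q-p)\leq\frac{\mu_q(x)-\mu_p(x)}{q-p}\leq\theta(p)+\rho(q-p)\,.
\end{equation}
In particular, $\theta(q)\leq\theta(p)+2\rho(q-p)$.

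Let $p$ be an interior point of $J$. We apply the last inequality to $p'<q$, and we let first $p'$ and then $q$ decrease to $p$. This gives $\limsup_{q\downarrow p}\theta(q)\leq\liminf_{p'\downarrow p}\theta(p')$, so the right limit $\theta(p+)$ exists. Likewise, the left limit $\theta(p-)$ exists, and
$$\theta(p+)\leq\theta(p)\leq\theta(p-)\leq-c\,.$$
We next apply \eqref{eqslopes} to $p'<q$ and we let $p'$ decrease to $p$:
$$\theta(q)-\rho(q-p)\leq\frac{\mu_q(x)-\mu_p(x)}{q-p}\leq\theta(p+)+\rho(q-p)\,.$$
Thus $\partial^+\mu_p(x)=\theta(p+)$, and similarly $\partial^-\mu_p(x)=\theta(p-)$. Every compact subinterval of $\cI_x$ lies in the interior of another one, so (i) is proved. We obtain (ii) by taking one-sided limits in $p$ in \eqref{eqsemi}, with $\rho(2\,\cdot)$ in place of $\rho$.

A function which has one-sided limits everywhere has at most countably many discontinuities. At the other points, $p\mapsto\mu_p(x)$ is differentiable with derivative $\theta(p)$, and $\theta$ is continuous. We cover $\cI_x$ by the interiors of countably many intervals $J$, and we add the right endpoint of $\cI_x$ to the exceptional set. The map is constant beyond this endpoint, and (iii) follows. \qed

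\subsection{Fluctuations: proof of theorem \ref{thmfluct}}

We take $\Delta=2$ and an interval $J\subset\cI_x$ containing $p$. At most $2k_1+2$ positions lie outside the blocks, so proposition \ref{propkey} gives
$$\E_p|\kappa F-S|=o(n)\,.$$
Given the frame, $T$ is equal to a constant plus $2S$. Let $M(t)=\E_p[S\,\ind_{T=t}]$. By \eqref{eqbalance}, we have $M(t+2)=\kappa\,\E_p[F\,\ind_{T=t}]$, whence
$$\sum_t|M(t+2)-M(t)|\leq\E_p|\kappa F-S|=o(n)\,.$$
Since $M$ has finite support, $\sup_tM(t)=o(n)$. For every $\delta>0$,
$$\sup_t\Prb_p(T=t)\leq\Prb_p(S<\delta n)+\frac{\sup_tM(t)}{\delta n}\,.$$
By proposition \ref{propdense}, the left-hand side tends to $0$. Finally, for every integer $A\geq1$,
$$\Prb_p\big(D(\widetilde0,\widetilde z)=t\big)\leq\Prb_p\big(|T-D(\widetilde0,\widetilde z)|>A\big)+(2A+1)\sup_{t'}\Prb_p(T=t')\,.$$
We let $n$ and then $A$ tend to infinity, and we conclude with lemma \ref{lemT}. \qed

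\end{document}
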